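# The composition factors of Galois groups of finite covers and geometric applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the genus zero theorem, conjectured by Guralnick and Thompson, to every dimension. Let $Y$ be a Fano variety of dimension $n$, or more generally a rationally connected variety of Calabi–Yau type. Then every composition factor of the Galois group of a finite morphism $\pi:Y\to X$ is cyclic, alternating, or of order bounded in terms of $n$. For primitive klt covers of $\mathbf P^n$ of any degree, we deduce the same conclusion from an inequality for $c_1(\pi_*\mathcal O_Y)$. We also obtain a Galoisness criterion in large prime degree.

## Introduction

Let $\pi:Y\to X$ be a finite morphism of degree $d$ between normal varieties. Then $\pi_*\mathcal O_Y$ is the integral closure of $\mathcal O_X$ in the field generated by a root of one polynomial. A basic problem is to decide what the geometry of $Y$ says about the Galois group of this polynomial. Tan and Zhang [TZ] computed $\pi_*\mathcal O_Y$ for Bring–Jerrard polynomials, and they sought a criterion for Galoisness valid in all degrees. In terms of $c_1(\pi_*\mathcal O_Y)$ and the ramification, they settled the case $d=3$ and obtained a partial answer for $d=5$.

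For curves much more is known. Guralnick and Thompson [GT] conjectured that, for covers of $\mathbf P^1$ of a given genus, only finitely many composition factors occur besides the cyclic and alternating groups. After work of many authors, including Liebeck–Saxl [LSa] and Liebeck–Shalev [LSh], the proof was completed by Frohardt and Magaard [FM2]. Neftin and Zieve [NZ] have since listed the primitive groups of large degree. These proofs rest on the explicit presentation of the fundamental group of a punctured line. In higher dimension the known counterpart concerns Galois covers: it is the Jordan property of rationally connected varieties, due to Prokhorov–Shramov [PS] and Birkar [Bi2].

The main result of this paper treats covers of arbitrary degree and dimension, Galois or not (Theorem 6.2):

> *For every $n$ there is a constant $C$ with the following property. If $Y$ is a rationally connected $n$-fold of Calabi–Yau type, then every composition factor of the Galois group of a finite morphism $Y\to X$ is cyclic, alternating, or of order at most $C$.*

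This applies to all klt Fano varieties and all projective toric varieties. For $n=1$ it is the genus zero theorem.

We also give a numerical form (Theorem 6.4). There is $\delta=\delta(n)>0$ such that the same conclusion holds for every primitive cover $Y\to\mathbf P^n$ with $Y$ klt and
$$-\deg c_1(\pi_*\mathcal O_Y)\le \tfrac12(n+1+\delta)\,d .$$
In no dimension can one take $\delta=1/42$. Finally, for the varieties $Y$ of the main result, a totally ramified cover of a smooth base is Galois if its degree is a large prime (Theorem 6.5).

The proof runs as follows. Averaging a Calabi–Yau boundary of $Y$ over the sheets gives one on $X$. Its coefficients are bounded below in terms of the fixed point ratios of the inertia elements, which are the quantities used for curves in [GT] and [FM2]. The minimal model program reduces the problem to a bounded family of Fano varieties. If all the ratios are negligible, we are in effect dealing with a Galois cover of a Calabi–Yau pair (§3).

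The difficulty lies in elements, such as transvections over a small field, which fix a definite proportion of the sheets. For curves these are handled in [FM2] by Scott's theorem on generation of linear groups. We use instead a finiteness theorem for the loop around a branch divisor (Theorem 4.1). It shows that these elements lie in a normal subgroup of bounded order.

The results of §3 are related to work on fundamental groups of Fano and Calabi–Yau pairs in [BFMS], [GLM] and [BF]. Our constants are not effective, and we use the classification of finite simple groups. We do not list the Galois groups themselves. The statement is false for rational maps in place of finite morphisms (Remark 6.6).

## Assumption

Varieties are normal, irreducible and projective over $\mathbf C$. Finite morphisms are surjective, and boundaries are effective $\mathbf Q$-divisors. We follow [Ko] for singularities of pairs.

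A *Calabi–Yau pair* is an lc pair $(X,B)$ with $K_X+B\sim_{\mathbf Q}0$. We write $b_D$ for the coefficient of a prime divisor $D$ in $B$. A variety is *of Calabi–Yau type* if it carries a klt Calabi–Yau pair. It is *of Fano type* if it carries a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample.

The Galois group of $\pi:Y\to X$ is that of the Galois closure of $\mathbf C(Y)/\mathbf C(X)$, acting on the $d$ sheets. We call $\pi$ *primitive* if this action is primitive. As in [TZ], $R_\pi$ is the ramification divisor and $B_\pi=\pi_*R_\pi$.

For a finite group $G$, let $\nu(G)$ be the product of the orders of its non-abelian composition factors. Thus $\nu(G)=\nu(N)\nu(G/N)$ for every normal subgroup $N$.

## 1. Ramification and Calabi–Yau boundaries

In this section we shall show how boundaries behave under finite morphisms and contractions.

A *$G$-cover* of $X$ is a Galois extension of $\mathbf C(X)$ with group $G$. Each prime divisor $D$ has a cyclic inertia group $I_D$, defined up to conjugacy. We put
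$$\Delta_G=\sum_{D\subset X}\bigl(1-1/|I_D|\bigr)D .$$

**(1.1) Known results.** We shall use the following.

(a) A variety of Fano type is rationally connected [Zh] and of Calabi–Yau type. After a small $\mathbf Q$-factorialization, the minimal model program (MMP) of any divisor can be run on it [BCHM]. Being of Fano type is preserved by the steps of an MMP, by contractions, and by $\mathbf Q$-factorial dlt modifications of Calabi–Yau pairs ([PSh, Lemma 2.8], [Bi1, 2.13]).

(b) For fixed $n$ and $\varepsilon>0$, the $\varepsilon$-lc Fano $n$-folds are bounded [Bi2, Theorem 1.1]. The rationally connected $n$-folds carrying an $\varepsilon$-lc Calabi–Yau pair are bounded up to isomorphism in codimension one [Bi3, Theorem 1.6]. For varieties of Fano type the latter already follows from [Bi2].

(c) Let $(X,\Delta)$ be klt, and let $\Delta'=\sum(1-1/e_j)D_j\le\Delta$. The orbifold fundamental group of $(V^{\rm sm},\Delta')$ is finite for suitable small neighbourhoods $V$ of any point. That of $(X^{\rm sm},\Delta')$ is finite if $-(K_X+\Delta)$ is ample [Br, Theorems 1 and 2].

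(d) A finite group acting faithfully on a rationally connected $n$-fold has a normal abelian subgroup of index bounded in terms of $n$ ([PS], [Bi2]).

**(1.2) Marked groups.** Let $D_1,\dots,D_s$ be distinct prime divisors on $X$. Their *marked group* is $\Gamma=\pi_1(X^{\rm sm}\setminus\bigcup D_j)$, together with the conjugacy classes of the meridians $\gamma_j$ around the $D_j$.

The marked group is unchanged by isomorphisms in codimension one. If $X$ and the degree of $\sum D_j$ are bounded, then only finitely many marked groups occur. This follows by stratifying the parameter space, taking simultaneous log resolutions, and applying Ehresmann's theorem.

The next lemma is a variant of [FG, Lemma 1.1].

**Lemma 1.3.** *Let $\pi:Y\to X$ be finite of degree $d$, and let $(Y,\Delta)$ be klt. Put $B=(B_\pi+\pi_*\Delta)/d$. Then $(X,B)$ is klt. If $(Y,\Delta)$ is a Calabi–Yau pair, so is $(X,B)$.*

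*Proof.* Define $K_X$ and $K_Y$ by the same rational form. Then $K_X+B=\pi_*(K_Y+\Delta)/d$, which proves the last assertion once the first is known.

Locally on $X$ we can write $K_Y+\Delta=\operatorname{div}(u)/r$. Then $K_X+B=\operatorname{div}(\operatorname{Nm}u)/rd$ is $\mathbf Q$-Cartier. These two formulas also compute the crepant pullbacks to any birational model of $X$ and to its normalization in $\mathbf C(Y)$.

Let $E$ be a divisor over $X$. Let $E_i$ be the divisors over $Y$ lying above it, with ramification indices $e_i$, residue degrees $f_i$ and crepant coefficients $\beta_i<1$. The crepant coefficient of $E$ is
$$\frac1d\sum f_i(e_i-1+\beta_i)=1-\frac1d\sum f_i(1-\beta_i)<1 .\qquad\square$$

The following way of rounding coefficients is standard in the theory of complements ([PSh], [Bi1]). Put
$$\Phi=\Bigl\{1-\frac1e,\ 1-\frac7{8e}\ \Bigm|\ e=1,2,\dots\Bigr\}.$$

**Lemma 1.4.** *For each $n$ there are an integer $m_0\ge1$ and a rational number $\eta\in(0,1)$ with the following property. Let $X$ be of Fano type and of dimension $\le n$, and let $\Delta$ have coefficients in $\Phi$. Suppose that $B\ge(1-\eta)\Delta$ for some Calabi–Yau pair $(X,B)$. Then there is a Calabi–Yau pair $(X,B^+)$ with $B^+\ge\Delta$ and $m_0(K_X+B^+)\sim0$.*

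*Proof.* We may assume that $X$ is $\mathbf Q$-factorial. Run the MMP of $-(K_X+\Delta)$, ending with $X_1$. The pair $(X_1,B_1)$ is still Calabi–Yau, so $(X_1,(1-\eta)\Delta_1)$ is lc. For $\eta$ small, the ACC for lc thresholds [HMX, Theorem 1.1] shows that $(X_1,\Delta_1)$ is lc.

Suppose that the MMP ends with a Mori fibre space, with general fibre $S$. Then $K_S+\Delta_S$ is ample, while $-(K_S+(1-\eta)\Delta_S)$ is nef. So $\Delta_S\neq0$, and $K_S+t\Delta_S\equiv0$ for some $t\in[1-\eta,1)$. For $\eta$ small this contradicts the global ACC [HMX, Theorem 1.5].

Hence $-(K_{X_1}+\Delta_1)$ is nef. By [Bi1, Theorem 1.7] there is an lc pair $(X_1,B_1^+)$ with $B_1^+\ge\Delta_1$ and $m_0(K_{X_1}+B_1^+)\sim0$, where $m_0$ depends only on $n$. Each step of the MMP was $(K+\Delta)$-positive. So the crepant transform $B^+$ of $B_1^+$ on $X$ satisfies $B^+\ge\Delta$. $\square$

**Definition 1.5.** Let $\varphi:\mathbf N\to\mathbf N$ be a function. A *$\varphi$-weight* on a finite group $G$ is a class function $\chi:G\to[0,1]$ such that:

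1. $\chi(1)=1$, and $\chi(g)\le3/4$ for $g\ne1$;
2. for each $r$, any set of at most $r$ elements with $\chi\ge1/r$ generates a subgroup of order at most $\varphi(r)$.

For a subgroup $I$ we put
$$c_\chi(I)=1-\frac1{|I|}\sum_{g\in I}\chi(g).$$

Note that $c_\chi(I)\ge1/8$ if $I\ne1$. A $\varphi$-weight restricts to a $\varphi$-weight on any subgroup. It induces the $\varphi$-weight $\bar\chi(gN)=\max_{gN}\chi$ on any quotient $G/N$. The characteristic function of the identity is a weight, which we call *trivial*. It has $c_\chi(I)=1-1/|I|$.

Let $L$ be a $G$-cover of $X$, and let $h:X\to T$ be a contraction. The algebraic closure of $\mathbf C(T)$ in $L$ is a $G/N$-cover of $T$, for a normal subgroup $N$ which we call the *fibre group*. On a general fibre $S$ we get an $N$-cover. If $D$ dominates $T$, then the inertia group along each component of $D\cap S$ is $G$-conjugate to $I_D$.

**Lemma 1.6.** *In this situation let $(X,B)$ be a klt Calabi–Yau pair, let $\chi$ be a weight, and let $\lambda,\mu\in[0,1]$. Suppose that*
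$$b_D\ge\min\{\mu,\ \lambda c_\chi(I_D)\}\quad\text{for all prime divisors } D\subset X .$$
*Then there is a klt Calabi–Yau pair $(T,B_T)$ satisfying the same inequalities for $G/N$ and $\bar\chi$.*

*Proof.* Ambro's canonical bundle formula [Am, Theorem 4.1 and its proof] gives a klt Calabi–Yau pair $(T,B_T)$ in which $B_T$ is the discriminant divisor plus an effective divisor.

Let $P\subset T$ be a prime divisor. Let $D$ be a component of $h^*P$ which dominates $P$, and let $m$ be its multiplicity. By the definition of the discriminant,
$$b_P\ge1-(1-b_D)/m\ge b_D .$$
This settles the case $b_D\ge\mu$.

The image of $I_D$ in $G/N$ has index at most $m$ in $I_P$. Hence $1-c_{\bar\chi}(I_P)\ge(1-c_\chi(I_D))/m$. If $b_D\ge\lambda c_\chi(I_D)$, we get
$$b_P\ge\lambda\bigl(1-(1-c_\chi(I_D))/m\bigr)\ge\lambda c_{\bar\chi}(I_P).\qquad\square$$

## 2. Fixed point ratios of a primitive group

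In this section we shall produce weights from primitive permutation groups. We write $\operatorname{fpr}(g)$ for the proportion of points fixed by $g$.

The following is known. The bound $2/3$ and the case of large fields are in [LSa], non-subspace actions are in [LSh], and subspace actions are in [FM1].

**Theorem 2.1.** *For each $r$ there is $c$ with the following property. Let $P$ be an almost simple primitive group whose socle $T$ is of Lie type, with $|T|>c$. Let $1\ne g\in P$ have $\operatorname{fpr}(g)\ge1/r$. Then $\operatorname{fpr}(g)\le2/3$, the group $T$ is classical over a field with at most $c$ elements, and $g$ is induced by a linear map of the natural module having an eigenspace of codimension at most $c$.*

**Lemma 2.2.** *Let $V$ be a finite-dimensional vector space over $\mathbf F_q$. If $g_1,\dots,g_r\in GL(V)$ satisfy $\operatorname{rank}(g_i-1)\le c$, then they generate a group of order at most $q^{(rc)^2}$.*

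*Proof.* Put $U=\bigcap\ker(g_i-1)$ and $W=\sum\operatorname{im}(g_i-1)$. The group lies in $1+\operatorname{Hom}(V/U,W)$. $\square$

**Proposition 2.3.** (1) *There is a function $\varphi$ with the following property. Every primitive group $G$ has a quotient $\bar G$ with a $\varphi$-weight $\chi$ such that $\nu(\bar G)=\nu(G/\operatorname{soc}G)$ and $\operatorname{fpr}(g)\le\chi(\bar g)$ for all $g\in G$.*

(2) *Let $G_i$ be primitive groups whose socles are powers of simple groups $T_i$ of Lie type, with $|T_i|\to\infty$. Then there is a function $\varphi$ such that $\operatorname{fpr}$ is a $\varphi$-weight on $G_i$ for all large $i$.*

*Proof.* Suppose first that $G$ is affine, with socle $V=\mathbf F_p^k$. Take $\bar G=G/V\le GL(V)$ and $\chi(x)=p^{-\operatorname{rank}(x-1)}$. Then (1) follows from Lemma 2.2.

Otherwise the socle is $M=T^{(1)}\times\dots\times T^{(k)}$, with all factors isomorphic to a non-abelian simple group $T$, and $C_G(M)=1$. By the O'Nan–Scott theorem [LPS], one of the following holds.

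(a) $G\le P\wr S_k$ in the product action, where $P$ is almost simple and primitive with socle $T$. A point stabilizer $M_\omega$ is then a product of proper subgroups of the factors.

(b) There are disjoint subsets of $\{1,\dots,k\}$, each of size at least two, such that $M_\omega$ is the product of one full diagonal subgroup for each subset. We call these subsets *blocks*. There are none if $M_\omega=1$.

**Step 1.** Let $\mu\ge5$ be the least index of a proper subgroup of $T$. Let $A\subset T$ be the set of elements inverted by an automorphism $\alpha$, and let $a=|A|/|T|$.

If $t\in A$ and $v\in At^{-1}$, then $\alpha(v)=t^{-1}v^{-1}t$. So for $t\ne t'$ in $A$, the set $At^{-1}\cap At'^{-1}$ centralizes $t't^{-1}$ and has density at most $1/\mu$. Therefore $ra-\binom r2/\mu\le1$ for all $r\le|A|$.

Let $\theta(T)$ be the maximum of $1/\mu$ and of all these numbers $a$. It follows that $\theta(T)\le3/4$, and that $\theta(T)\to0$ as $|T|\to\infty$.

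**Step 2.** We claim that if $g$ moves $s$ of the $k$ factors, then
$$\operatorname{fpr}(g)\le\theta(T)^{\lceil s/12\rceil}.\tag{2.3.1}$$

Choose disjoint pairs $\{j,gj\}$, for $j$ in a set $J$ of moved indices, so that any block contained in their union is one of the pairs. Suppose that $t$ pairs have been chosen. The next pair need only avoid their $2t$ indices, and the remaining indices of those blocks which meet them and have at most two indices left. These are at most $6t$ indices, and they exclude at most $12t$ values of $j$. So we can reach $|J|\ge s/12$.

Let $T_J=\prod_{j\in J}T^{(j)}$. Consider a $T_J$-orbit containing a fixed point $\omega$ of $g$. For $t\in T_J$, the point $t\omega$ is fixed if and only if $t^{-1}\,gtg^{-1}\in M_\omega$.

In case (a) this confines each $t_j$ to a proper subgroup. In case (b) it forces $t_j=1$, unless $\{j,gj\}$ is a block, in which case $t_j$ is inverted by a fixed automorphism. This proves the claim.

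**Step 3.** For (1), let $\bar G$ be the image of $G$ in $S_k$, and put $\chi(\sigma)=(3/4)^{\lceil|\operatorname{supp}\sigma|/12\rceil}$. Elements with $\chi\ge1/r$ have support bounded in terms of $r$, so $\chi$ is a $\varphi$-weight for a universal $\varphi$. The kernel of $G/M\to\bar G$ embeds in $\operatorname{Out}(T)^k$, which is solvable. This proves (1).

For (2), fix $r$, let $i$ be large, and let $1\neq g\in G_i$ have $\operatorname{fpr}(g)\ge1/r$. By (2.3.1), $g$ normalizes each factor. It acts non-trivially on some $T^{(j)}$.

In case (b) we have $M_\omega\cap T^{(j)}=1$. The criterion of Step 2, applied to the $T^{(j)}$-orbits, gives $\operatorname{fpr}(g)\le1/\mu$. This is impossible for large $i$.

In case (a) we have $g=(g_1,\dots,g_k)\in P^k$ and $\operatorname{fpr}(g)=\prod\operatorname{fpr}(g_j)$. By Theorem 2.1, $\operatorname{fpr}(g)\le2/3$. Moreover only boundedly many $g_j$ are non-trivial, and each is induced by a linear map with fixed space of bounded codimension, over a bounded field. By Lemma 2.2, any $r$ such elements generate a group of order bounded in terms of $r$.

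For each $r$ we have omitted only finitely many $i$, and we enlarge $\varphi(r)$ to allow for them. $\square$

## 3. Galois covers of a Calabi–Yau pair

In this section we shall bound $\nu(G)$ when the whole of $\Delta_G$ fits into a Calabi–Yau boundary.

**Lemma 3.1.** *Let $X$ be rationally connected of dimension $\le n$, with a $G$-cover such that $(X,\Delta_G)$ is an $\varepsilon$-lc Calabi–Yau pair. Then $\nu(G)$ is bounded in terms of $n$ and $\varepsilon$.*

*Proof.* The coefficients of $\Delta_G\sim_{\mathbf Q}-K_X$ lie in $[1/2,1-\varepsilon]$. By (1.1)(b) and (1.2), there are finitely many possibilities for the marked group together with the ramification indices. Choose one pair for each possibility. The quotient $G$ of the marked group defines a cover of the chosen pair with the same indices. So we may assume that $(X,\Delta_G)$ is fixed.

Let $Z$ be the normalization of $X$ in the cover. By (1.1)(c), $X$ is covered by finitely many open sets $V$ whose orbifold groups are finite. The stabilizer of a connected component of the preimage of $V$ is conjugate to the image of such a group. Hence the elements of $G$ having a fixed point on $Z$ lie in at most $c$ conjugacy classes, where $c$ depends only on the pair.

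The variety $Z$ is klt with $K_Z\sim_{\mathbf Q}0$. So its tangent sheaf is semistable of slope zero [Gu], and the same holds for the sheaves of reflexive $p$-forms. For such a sheaf, $h^0$ is at most the rank. On a $G$-equivariant resolution $\tilde Z$, Hodge symmetry now gives $\sum_ph^p(\mathcal O_{\tilde Z})\le2^n$. Thus
$$L(g)=\sum_p(-1)^p\operatorname{tr}\bigl(g\mid H^p(\tilde Z,\mathcal O)\bigr)$$
satisfies $|L(g)|\le2^n$.

The mean of $L$ over $G$ is the Euler characteristic of $\mathcal O_{\tilde Z/G}$. It equals $1$, since $\tilde Z/G$ is rationally connected with rational singularities. So $L(g)\ne0$ for at least $2^{-n}|G|$ elements $g$. By the holomorphic Lefschetz theorem, these elements have fixed points.

Consequently some conjugacy class has at least $|G|/(2^nc)$ elements. In other words, some element has a centralizer of order at most $2^nc$. By Hartley's theorem [Ha, Theorem A], a finite group with such an element has a solvable normal subgroup of index bounded in terms of $2^nc$. $\square$

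**Theorem 3.2.** *Let $X$ be of Fano type and of dimension $\le n$, with a $G$-cover. Suppose that $\Delta_G\le B$ for some Calabi–Yau pair $(X,B)$. Then $\nu(G)$ is bounded in terms of $n$.*

*Proof.* We use induction on $\dim X$. By Lemma 1.4 we may assume that $m_0(K_X+B)\sim0$. Pass to a $\mathbf Q$-factorial dlt modification. The new divisors have coefficient one, so we still have $\Delta_G\le B$. Now $(X,\Delta_G)$ is klt.

If $\Delta_G=B$, then this pair is $(1/m_0)$-lc, and Lemma 3.1 applies.

Otherwise $K_X+\Delta_G$ is not pseudo-effective. After running its MMP we may assume that there is a Mori fibre space $X\to T$. Let $N$ be the fibre group and $S$ a general fibre. The normalization of $S$ in its $N$-cover is a klt Fano variety on which $N$ acts faithfully. So $\nu(N)$ is bounded, by (1.1)(a) and (d).

Choose a klt Calabi–Yau pair $(X,B_0)$. Apply Lemma 1.6 to the klt boundary $(1-\eta)B+\eta B_0$ and the trivial weight. This gives a Calabi–Yau pair $(T,B_T)$ with $B_T\ge(1-\eta)\Delta_{G/N}$. Since $T$ is of Fano type, Lemma 1.4 and the induction hypothesis bound $\nu(G/N)$. $\square$

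## 4. The loop around a branch divisor

In this section we shall prove the topological result which controls elements with many fixed points.

**Theorem 4.1.** *Let $X$ be of Fano type, and let $D_1,\dots,D_s$ be distinct prime divisors with marked group $(\Gamma;\gamma_1,\dots,\gamma_s)$. Let $e_j\in\{1,2,\dots,\infty\}$, and let $\Gamma_0$ be the normal closure of the elements $\gamma_j^{e_j}$ with $e_j<\infty$. Suppose that $(X,B)$ is a Calabi–Yau pair with*
$$b_{D_j}\ge1-1/e_j\ \text{ for all }j,\qquad b_{D_1}>1-1/e_1 .$$
*Then there is a finitely generated normal subgroup $\Lambda$ of $\Gamma$ with $\gamma_1^{e_1}\in\Lambda\subset\Gamma_0$.*

*Proof.* Write $D=D_1$. We shall construct a rational fibration of $X$ whose general fibre meets $D$, and such that the fundamental group of the open fibre has finite image in $\Gamma/\Gamma_0$.

**Step 1. A Mori fibre space.** Fix a rational $t$ with $0<t\le b_D-(1-1/e_1)$. Take a $\mathbf Q$-factorial dlt modification of $(X,B)$, and run the MMP of $K+B-tD\sim_{\mathbf Q}-tD$. It does not contract $D$, since every step is $D$-positive. It ends with a Mori fibre space $h:X'\to T$.

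We keep the same letters for the transforms of divisors. Then $(X',B)$ is lc, $(X',B-tD)$ is dlt, and $D$ is $h$-ample.

Let $\Theta$ have coefficient one along $\lfloor B-tD\rfloor$, coefficient $1-1/e_j$ along each remaining $D_j$, and coefficient zero elsewhere. Then $\Theta\le B-tD$. Every divisor of $X'$ which is exceptional over $X$ lies in $\lfloor\Theta\rfloor$.

Let $S$ be a general fibre of $h$, of dimension $m$. Let $\Pi$ be the quotient of $\pi_1(S^{\rm sm}\setminus\Theta_S)$ obtained by killing the $e$-th power of the meridian of each component with coefficient $1-1/e<1$. For a small dense open set $V$ common to $X$ and $X'$, the homomorphism $\pi_1(S\cap V)\to\Gamma/\Gamma_0$ factors through $\Pi$.

If $m=1$, then $S=\mathbf P^1$ and $\deg\Theta_S<2$. So $\Pi$ is finite, and we go to Step 5 with $\psi=h$.

Assume that $m\ge2$. Each horizontal component of $\lfloor\Theta\rfloor$ is normal and $h$-ample. Its restriction to $S$ is therefore normal and connected, hence irreducible. Call these restrictions $S_1,\dots,S_k$, and their meridians $\mu_1,\dots,\mu_k$.

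The pair $(S,(B-tD)_S-\sum S_a)$ is klt, and the negative of its log canonical divisor is ample. By (1.1)(c),
$$\Pi/\langle\!\langle\mu_1,\dots,\mu_k\rangle\!\rangle\ \text{ is finite.}\tag{4.1.1}$$

**Step 2. Each $\mu_a$ is central in $\Pi$.** This is a classical type of argument; compare [No]. By the Lefschetz theorem we may cut by general hyperplanes until $S$ is a surface. Then $C=S_a$ is an irreducible ample curve, and $(S,\Theta_S)$ is dlt.

Consider a point of $C$. If a second component of $\lfloor\Theta_S\rfloor$ passes through it, then it is a smooth point of $S$ and a node of $\Theta_S$.

Otherwise the pair is plt there. So $(S,C)$ is analytically a cyclic quotient of $(\mathbf C^2,\{x=0\})$. On $\mathbf C^2$, the rest of the boundary has intersection number less than one with $\{x=0\}$. Its coefficients are at least $1/2$, so it is either empty or a single smooth transversal branch. Such a branch can be made $\{y=0\}$ equivariantly.

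Thus the pair is locally toric along $C$. Hence a punctured tubular neighbourhood $U$ of $C$, with $\Theta_S$ removed, retracts to a Seifert manifold with oriented base and fibres. Its general fibre is $\mu_a$, which is therefore central in $\pi_1(U)$.

The tubular neighbourhood contains a general member of a very ample system $|lC|$. So $\pi_1(U)\to\pi_1(S^{\rm sm}\setminus\Theta_S)$ is onto, and the assertion follows.

**Step 3. A map to a torus.** By Step 2 and (4.1.1), the centre of $\Pi$ has finite index. By Schur's theorem, $[\Pi,\Pi]$ is finite.

The $\mu_a$ span $H_1(\Pi,\mathbf Q)$. A general complete intersection curve $\ell\subset S$ gives the relation $\sum(S_a\cdot\ell)\mu_a=0$ there. So $\Pi$ is finite if $k\le1$, and in this case we again go to Step 5 with $\psi=h$.

Let $k\ge2$. Since $h$ is an extremal contraction, there are integers $m_a>0$ and rational functions $u_2,\dots,u_k$ on $X'$ with
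$$\operatorname{div}(u_a|_S)=m_aS_a-m_1S_1 .$$
The map $u=(u_2,\dots,u_k):S\setminus\bigcup S_a\to(\mathbf C^*)^{k-1}$ induces a homomorphism $u_*:\Pi\to\mathbf Z^{k-1}$ whose image has finite index. Since $\dim H_1(\Pi,\mathbf Q)\le k-1$, the kernel of $u_*$ is finite. Put
$$\psi=(h,u):X'\dashrightarrow T\times(\mathbf C^*)^{k-1}.$$

**Step 4. $D$ dominates the target of $\psi$.** Recall that in a dlt pair, each component of an intersection of $i$ reduced boundary components is normal of codimension $i$, and the pair has normal crossings at its generic point [Ko, Theorem 4.16].

We first show that $k\le m$. Otherwise, take a curve $C$ which is a component of $S_1\cap\dots\cap S_{m-1}$. It meets the ample divisors $S_m$ and $S_{m+1}$, at distinct points. Adjunction gives $(K_S+(B-tD)_S)\cdot C\ge0$. This contradicts the ampleness of $D_S$.

So $W=S_1\cap\dots\cap S_k$ is non-empty of pure dimension $m-k$. Let $D_0$ be a component of $D_S$. Since $(S,B_S)$ is lc, $D_0$ contains no component of $W$.

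The map $(1:u_2:\dots:u_k):S\dashrightarrow\mathbf P^{k-1}$ is given by the ample divisors $m_aS_a$, which we may take to be Cartier. Its base locus is $W$. Suppose that the image of $D_0$ is not dense, and choose a point outside its closure. Then $k-1$ hyperplanes meeting in this point cut out exactly $W\cap D_0$ on $D_0$. So $W\cap D_0$ is non-empty of dimension at least $(m-1)-(k-1)=\dim W$. This is a contradiction.

**Step 5. Conclusion.** Take the Stein factorization of $\psi$. After shrinking $V$, we get a topologically locally trivial fibration of $V$ with connected fibre $F$. Let $\Lambda'$ be the image of $\pi_1(F)$ in $\Gamma$. It is finitely generated. It is normal, since $\pi_1(V)\to\Gamma$ is onto.

Since $D$ dominates the base, the closure of $F$ meets $D$ transversally at a general point. So $\gamma_1\in\Lambda'$.

The image of $\pi_1(F)$ in $\Pi$ is finite, because either $\Pi$ is finite or this image lies in $\ker u_*$. Hence $\Lambda=\Lambda'\cap\Gamma_0$ has finite index in $\Lambda'$. It is therefore finitely generated. It is also normal in $\Gamma$ and contains $\gamma_1^{e_1}$. $\square$

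## 5. Covers with a weight

In this section we shall combine the results of §§3 and 4.

Fix $n$ and $\varphi$. Let $m_0$ and $\eta$ be as in Lemma 1.4, and put $\varepsilon=1/(m_0+1)$. It is important that $\varepsilon$ depends only on $n$. Given a pair $(X,B)$, a $G$-cover of $X$ and a $\varphi$-weight $\chi$ on $G$, we consider the condition
$$b_D\ge\min\{1-\varepsilon,\ (1-\delta)c_\chi(I_D)\}\quad\text{for all prime divisors }D\subset X.\tag{$*_\delta$}$$

**Lemma 5.1.** *There are $\delta\in(0,1)$ and $C$, depending only on $n$ and $\varphi$, with the following property. If $X$ is an $\varepsilon$-lc Fano variety of dimension $\le n$ and $(X,B)$ is a Calabi–Yau pair satisfying $(*_\delta)$, then $\nu(G)\le C$.*

*Proof.* Suppose not. Then there are data $(X_i,B_i,G_i,\chi_i)$ satisfying $(*_{\delta_i})$, with $\delta_i\to0$ and $\nu(G_i)\to\infty$. We pass to subsequences freely.

Each branch divisor has coefficient at least $1/16$ in $B_i\sim_{\mathbf Q}-K_{X_i}$. So the branch loci have bounded degree. By (1.1)(b) and (1.2), we may assume that the branch divisors $D_{i1},\dots,D_{is}$ have a marked group $(\Gamma;\gamma_1,\dots,\gamma_s)$ independent of $i$. Let $\rho_i:\Gamma\to G_i$ be the monodromy, let $g_{ij}=\rho_i(\gamma_j)$, and let $b_{ij}$ be the coefficient of $D_{ij}$ in $B_i$.

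**Step 1.** For each $j$ we define $e_j$ and $a_j\in\Phi$ with $\liminf_ib_{ij}\ge a_j$.

If $b_{ij}\ge1-\varepsilon$ for all $i$, put $e_j=\infty$ and $a_j=1-\varepsilon$.

Otherwise we may assume that $1-\varepsilon>b_{ij}\ge(1-\delta_i)c_{\chi_i}(\langle g_{ij}\rangle)$ for all $i$. An element with $\chi_i\ge1/r$ has order at most $\varphi(r)$, so a cyclic group contains at most $\varphi(r)^2$ such elements. If the order of $g_{ij}$ tended to infinity, then $c_{\chi_i}(\langle g_{ij}\rangle)$ would tend to one, which is impossible. So we may assume that this order is a constant $o_j$, and that $\chi_i(g_{ij}^a)$ converges for each $a\in\mathbf Z/o_j$.

Let $A_j\le\mathbf Z/o_j$ be generated by those $a$ for which the limit is positive, and let $e_j$ be its index. Then
$$\lim_ic_{\chi_i}(\langle g_{ij}\rangle)\ \ge\ 1-\frac{1+\frac34(|A_j|-1)}{e_j|A_j|}.$$
If $A_j=0$, put $a_j=1-1/e_j$; in this case $g_{ij}^{e_j}=1$. If $A_j\ne0$, put $a_j=1-7/(8e_j)$. Let $J$ be the set of indices of this last kind.

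By the definition of $A_j$, there is $r_0$ such that for all large $i$ and all $j$ with $e_j<\infty$,
$$g_{ij}^{e_j}\text{ is a product of at most }r_0\text{ elements with }\chi_i\ge1/r_0.\tag{5.1.1}$$

**Step 2.** Fix one large index $i_0$, and write $X=X_{i_0}$ and $D_j=D_{i_0j}$. Then $B_{i_0}\ge(1-\eta)\sum a_jD_j$. Lemma 1.4 gives a Calabi–Yau pair $(X,B^+)$ with $B^+\ge\sum a_jD_j$ and with $m_0B^+$ integral.

Since $1-\varepsilon>1-1/m_0$, the divisors with $e_j=\infty$ have coefficient one in $B^+$. So $B^+\ge\sum(1-1/e_j)D_j$, with strict inequality for $j\in J$.

Apply Theorem 4.1 to each $j\in J$, and take the product of the resulting subgroups. We get a finitely generated normal subgroup $\Lambda$ of $\Gamma$ which lies in $\Gamma_0$ and contains $\gamma_j^{e_j}$ for all $j\in J$.

**Step 3.** Each generator of $\Lambda$ is a fixed product of conjugates of the elements $\gamma_j^{\pm e_j}$. By (5.1.1) there is $r$, independent of $i$, such that $M_i=\rho_i(\Lambda)$ lies in a subgroup generated by at most $r$ elements with $\chi_i\ge1/r$. Hence $M_i$ is a normal subgroup of $G_i$ of order at most $\varphi(r)$.

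In $G_i/M_i$, the image of $\gamma_j$ has order dividing $e_j$ whenever $e_j<\infty$. So $\Gamma\to G_i/M_i$ defines a cover of the fixed variety $X$ with $\Delta_{G_i/M_i}\le B^+$. By Theorem 3.2, $\nu(G_i/M_i)$ is bounded. Thus $\nu(G_i)$ is bounded, a contradiction. $\square$

We come to the main result of this section.

**Theorem 5.2.** *There are $\delta\in(0,1)$ and $C$, depending only on $n$ and $\varphi$, with the following property. Let $X$ be rationally connected of dimension $\le n$, and let $(X,B)$ be a klt Calabi–Yau pair. If a $G$-cover of $X$ and a $\varphi$-weight on $G$ satisfy $(*_\delta)$, then $\nu(G)\le C$.*

*Proof.* Take $\delta$ from Lemma 5.1. We use induction on $\dim X$.

There are finitely many exceptional divisors of log discrepancy less than $\varepsilon$ with respect to $(X,B)$. By [BCHM] there is a $\mathbf Q$-factorial crepant model extracting exactly these. They have coefficient greater than $1-\varepsilon$, so $(*_\delta)$ holds on this model. Thus we may assume that $X$ is $\mathbf Q$-factorial and $\varepsilon$-lc.

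If $B=0$, then $(*_\delta)$ gives $\Delta_G=0$, and Lemma 3.1 applies.

If $B\ne0$, then $K_X$ is not pseudo-effective. By [BCHM] its MMP ends with a Mori fibre space, which we again write as $X\to T$. All our hypotheses are preserved, including that $X$ is $\varepsilon$-lc.

Let $N$ be the fibre group. Lemma 5.1, applied to a general fibre, bounds $\nu(N)$. The base $T$ is rationally connected, and by Lemma 1.6 it satisfies the hypotheses for $G/N$ and $\bar\chi$. So $\nu(G/N)$ is bounded by induction. $\square$

## 6. Some applications in algebraic geometry

We shall now apply Theorem 5.2 to a finite morphism $\pi:Y\to X$ of degree $d$ with Galois group $G$.

The coefficient of $D$ in $B_\pi$ is $d$ minus the number of orbits of $I_D$ on the sheets. By Burnside's lemma,
$$\operatorname{coeff}_D(B_\pi/d)=1-\frac1{|I_D|}\sum_{g\in I_D}\operatorname{fpr}(g).\tag{6.0}$$

**Theorem 6.1.** *For each $n$ there are a rational $\delta\in(0,1)$ and a constant $C$ with the following property. Let $\pi:Y\to X$ be primitive of degree $d$, with $X$ rationally connected of dimension $\le n$. Suppose that $B\ge(1-\delta)B_\pi/d$ for some klt Calabi–Yau pair $(X,B)$. Then:*

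1. *$\nu(G/\operatorname{soc}G)\le C$;*
2. *every composition factor of $G$ is cyclic, alternating, or of order at most $C$.*

*Proof.* Take $\bar G$ and $\chi$ from Proposition 2.3(1). By (6.0), the $\bar G$-cover satisfies $(*_\delta)$. So (1) follows from Theorem 5.2.

For (2) it remains to treat the socle. If no $\delta$ and $C$ work, then there are examples with $\delta_i\to0$ whose socles are powers of groups $T_i$ of Lie type, with $|T_i|\to\infty$. By Proposition 2.3(2), $\operatorname{fpr}$ is a $\varphi$-weight on $G_i$ for a single $\varphi$ and all large $i$. By (6.0), the condition $(*_{\delta_i})$ holds. So Theorem 5.2 bounds $\nu(G_i)$ for large $i$. This contradicts $\nu(G_i)\ge|T_i|$. $\square$

In what follows, $\delta$ and $C$ are the constants obtained in this proof.

**Theorem 6.2.** *Let $Y$ be a rationally connected variety of Calabi–Yau type of dimension $\le n$, for instance a variety of Fano type. Let $\pi:Y\to X$ be any finite morphism. Then every composition factor of the Galois group of $\pi$ is cyclic, alternating, or of order at most $C$.*

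*Proof.* Choose a maximal chain of fields between $\mathbf C(X)$ and $\mathbf C(Y)$, and normalize $X$ in each of them. This factors $\pi$ into primitive morphisms. Every variety in the chain is rationally connected, and it is of Calabi–Yau type by Lemma 1.3. By the same lemma, each step satisfies the hypothesis of Theorem 6.1.

It remains to recall from [GT] that each composition factor of the whole tower occurs in one of its steps. Indeed, let $K\subset E\subset F$ be fields, and let $\tilde E$ and $\tilde F$ be the Galois closures over $K$. Then $\operatorname{Gal}(\tilde F/\tilde E)$ is a subdirect product of copies of a normal subgroup of the Galois group of $F/E$. $\square$

**Corollary 6.3.** *Let $R$ be a graded subring of $A=\mathbf C[x_0,\dots,x_n]$, where the variables have positive weights, and suppose that $A$ is finite over $R$. Then the conclusion of Theorem 6.2 holds for the Galois group of $\operatorname{Frac}A$ over $\operatorname{Frac}R$.*

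*Proof.* Write the two fields as $L_0(t)$ and $K_0(s)$, where $L_0$ and $K_0$ are the subfields of degree zero and $t$ and $s$ are homogeneous. Then $s=ut^a$ with $u\in L_0$, so $L_0(t)/L_0(s)$ is cyclic. The extension $L_0(s)/K_0(s)$ has the same Galois group as $L_0/K_0$. The latter comes from a finite morphism whose source is a weighted projective space, so Theorem 6.2 applies. $\square$

The discriminant of the trace form gives $2c_1(\pi_*\mathcal O_Y)\sim-B_\pi$ in every degree; compare [TZ, Theorem 5.3]. This leads to a criterion in terms of the first Chern class.

**Theorem 6.4.** *Let $Y$ be klt, and let $\pi:Y\to\mathbf P^n$ be primitive of degree $d$. Suppose that its Galois group has a composition factor of order greater than $C$ which is neither cyclic nor alternating. Then*
$$-\deg c_1(\pi_*\mathcal O_Y)>\tfrac12(n+1+\delta)\,d .$$
*If moreover $Y$ has Picard number one, then $K_Y$ is ample and $K_Y^n>\delta^nd$. In particular, the primitive morphisms from a fixed klt variety of Picard number one to $\mathbf P^n$ have only finitely many composition factors which are neither cyclic nor alternating.*

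*Proof.* By Lemma 1.3, $(\mathbf P^n,B_\pi/d)$ is klt. If the inequality fails, then $(1-\delta)B_\pi/d$ has degree at most $(1-\delta)(n+1+\delta)<n+1$. Adding a small multiple of a general hypersurface of large degree, we get a klt Calabi–Yau pair. This contradicts Theorem 6.1.

Suppose that $Y$ has Picard number one, and write $K_Y\equiv\kappa\,\pi^*\mathcal O(1)$. Then $\deg B_\pi=(\kappa+n+1)d$, so $\kappa>\delta$. Finally $K_Y^n=\kappa^nd$, which bounds $d$ when $Y$ is fixed. $\square$

The next result may be compared with [TZ, Theorem 5.5 and Proposition 5.7], which concern degrees 3 and 5.

**Theorem 6.5.** *Let $Y$ be as in Theorem 6.2, let $X$ be smooth, and let $\pi:Y\to X$ be finite of prime degree $p>C$. Then $\pi$ is Galois if and only if it is totally ramified over every component of its branch divisor.*

*Proof.* The condition is clearly necessary. If it holds, then every non-trivial inertia group is generated by a $p$-cycle, so $\Delta_G=B_\pi/p$. By Lemma 1.3 and Theorem 5.2 with the trivial weight, $\nu(G)\le C<p$.

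A non-solvable transitive group of degree $p$ has a non-abelian composition factor of order divisible by $p$. So $G$ is solvable, and hence $G\le AGL_1(\mathbf F_p)$.

All inertia groups lie in the translation subgroup $\mathbf Z/p$. By purity of the branch locus, $G/(\mathbf Z/p)$ defines an étale cover of $X$. Since $X$ is smooth and rationally connected, it is simply connected. Therefore $G=\mathbf Z/p$. $\square$

**Remark 6.6.** (1) Theorem 6.4 fails for $\delta=1/42$ in every dimension. For a prime $p\equiv\pm1\pmod 7$, the group $PSL_2(p)$ is a quotient of the $(2,3,7)$ triangle group. Its action on $p+1$ points gives a cover of curves $E\to\mathbf P^1$ with $\deg K_E\le(p+1)/42$. The induced morphism $Y=\operatorname{Sym}^nE\to\mathbf P^n$ has the primitive Galois group $PSL_2(p)\wr S_n$. Here $Y$ is smooth, and pulling back to $E^n$ shows that $\deg B_\pi\le(n+1+1/42)d$.

(2) For $n\ge2$, the klt hypothesis in Theorem 6.4 cannot be replaced by normality. Pull back $E\to\mathbf P^1$ by a linear projection $\mathbf P^n\dashrightarrow\mathbf P^1$ and normalize. The Galois group is $PSL_2(p)$, while $\deg B_\pi\le(2+1/42)d$.

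(3) Theorem 6.2 fails for dominant rational maps, already for $\mathbf P^2\dashrightarrow\mathbf P^2$. Take a rational elliptic surface with a section and non-constant $j$-invariant. For all large primes $\ell$, fibrewise multiplication by $\ell$ has Galois group $(\mathbf Z/\ell)^2\rtimes SL_2(\mathbf F_\ell)$. We do not know whether, for rational maps from rationally connected $n$-folds, the composition factors of Lie type have rank bounded in terms of $n$.
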